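\documentclass{amsart}
\usepackage{amsthm,amsfonts,amssymb}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\G}{\mathbf{G}}
\renewcommand{\H}{\mathbf{H}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\begin{document}
\setcounter{tocdepth}{1}
\title{Representations of quadratic forms in prime variables.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove a local-global principle for representing one positive definite quadratic form by another through a matrix all of whose entries are prime. It holds in codimension $\geq 7$, and in codimension $\geq 6$ for sums of squares. The proof combines the equidistribution of adelic orbits of the stabilizer with averages over commuting groups of rational rotations.
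\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{General comments.}
Let $Q$ and $T$ be positive definite symmetric integer matrices of sizes $n$ and $m$. A representation of $T$ by $Q$ is an integral $n\times m$ matrix $X$ satisfying
\begin{equation}\label{gram}
Q[X]:=X^tQX=T.
\end{equation}
When $Q$ is the identity, it expresses the form with matrix $T$ as a sum of $n$ squares of linear forms. This is the version of Waring's problem studied by Mordell \cite{Mordell} and Ko \cite{Ko}.

Can the entries of $X$ be taken to be prime? For $m=1$ and sums of squares this is the quadratic Waring--Goldbach problem, solved for five squares by Hua \cite{Hua} and for four by Green and Peluse \cite{GP}. For general $m$ one has to solve $m(m+1)/2$ simultaneous quadratic equations in primes. The general theorems on such systems \cite{CM,LX} require $n$ to be large compared with the number of equations. Even for solutions in integers, the classical result of Hsia, Kitaoka and Kneser \cite{HKK} requires $n\geq 2m+3$.

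We show that prime solutions exist as soon as the \emph{codimension} $n-m$ is at least $7$, however large $m$ may be.

\subsection{Statement of theorem.}

\begin{thm}\label{thm:main}
Let $Q$ be a positive definite symmetric integer matrix of size $n$, let $1\leq m\leq n-7$, and let $B\geq1$. There is a constant $c(Q,B)$ with the following property. Let $T$ be a symmetric integer matrix of size $m$ such that
\begin{enumerate}
\item the eigenvalues of $T$ are at least $c(Q,B)$, and their ratios are at most $B$;
\item $\det T$ has no square divisor greater than $B$;
\item for every prime $p$, equation \eqref{gram} has a solution with entries in $\Z_p^\times$.
\end{enumerate}
Then \eqref{gram} has a solution in which the absolute value of every entry is prime.

If $Q$ is diagonal, the same holds for $m\leq n-6$, and for $m\leq n-5$ when $n$ is even.
\end{thm}

In particular, subject to these conditions, a form in $m$ variables is a sum of $m+6$ squares of linear forms whose coefficients are primes up to sign. For odd $m$ one may use $m+5$ squares.

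Given (2), condition (3) is automatic once $p$ is large in terms of $Q$ and $B$. At the remaining primes it is necessary for a solution in large primes. We cannot ask in (2) that $\det T$ be squarefree, since a solution with odd entries forces $4^{m-1}\mid\det T$.

We deduce the theorem from Proposition \ref{prop:main}, which is more precise in three ways. It weakens (2). It lets us prescribe the position of $X$ approximately, so that the entries can be taken positive if the limiting real equation has a positive solution. Finally, it gives $P^{m(n-m-1)-o(1)}$ solutions when $T$ has size $P^2$, which is the expected exponent.

\subsection{Idea of the proof.}

\subsubsection{The stabilizer.}
The solutions of \eqref{gram} form a homogeneous space for $\SO_n$ with stabilizer $\SO_{n-m}$, and the integral solutions are governed by an adelic orbit of this stabilizer. When $n-m\geq3$ the orbit is equidistributed at a polynomial rate. We may therefore confine $X$ to a very thin congruence class and still have plenty of solutions. We may also sieve out the small prime factors of the entries. This does not yet produce primes.

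\subsubsection{Commuting rotations.}
Apply the Gram--Schmidt process to the coordinate vectors, two at a time. This gives mutually orthogonal planes $\Pi_1,\Pi_2,\dots$. A rotation of $\Pi_j$ moves the $j$th pair of rows of $X$ and leaves all later rows alone. We choose the congruence class so that many rational rotations of every $\Pi_j$ keep $X$ integral. The conditions for different planes are compatible because the rotations commute.

Averaging over the rotations of $\Pi_j$ lets us replace the primes in the $j$th pair of rows by a sieve model. These rotations also disturb the earlier rows. However, those rows have already been replaced by much coarser models, which we can expand in Fourier series.

\subsubsection{The stabilizer again.}
The replacement is valid for most values of the projection of $X$ to a certain subspace of dimension at most $4$. We need to know that our solutions do not accumulate over the exceptional values. A fibre of the projection is itself a set of representations, in codimension at least $n-m-4$, and we control it by a second use of equidistribution. This is the source of the number $7=4+3$.

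\subsection{Connection to existing work.}
Ellenberg and Venkatesh \cite{EV} proved the local-global principle for integral representations in bounded codimension. The idea of using the dynamics of the stabilizer for this purpose is theirs. Einsiedler, Lindenstrauss, Mohammadi and Wieser \cite{ELMW} proved an effective version in codimension $\geq3$, and we use their equidistribution theorem (Theorem \ref{thm:elmw} below). The counting statement that we draw from it is of the type studied in \cite{BR}.

Green and Peluse \cite{GP} force $x_1^2+x_2^2$ to have many split prime factors, average over the resulting rotations, and control the average by the Gowers $U^3$ norm. They also report a related proof by Ding, Li, Liu, Sun and Zhao. We take this device from their paper, and Lemmas \ref{lem:vn} and \ref{lem:mean} adapt their argument. We also use their statement of the $U^3$ estimate for the primes. In their problem the two pairs of variables do not interact, and the fibres are bounded by a divisor function. The new ingredients here are the triangular arrangement of rotations and models, which permits arbitrary $Q$, and the treatment of the fibres in \S\ref{sec:fibres}, which permits arbitrary $m$.

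For a single non-diagonal equation in primes, see \cite{Zhao,Green,Kowalska,Seven}. Our interest is in $m\geq2$. There we know of no earlier result in prime variables in which $n-m$ stays bounded as $m$ grows.

\section{Proof of Theorem \ref{thm:main}}

In \S\ref{sec:blocks} we state the main proposition, and in \S\ref{sec:implies} we derive the theorem from it. Section \ref{sec:count} collects what we need about counting integral representations; the dynamical part is proved in the Appendix. In \S\ref{sec:thin} we construct a set of representations admitting many rotations, and in \S\ref{sec:fibres} we study its projections. Section \ref{sec:rot} estimates averages over rotations, and \S\ref{sec:end} finishes the proof.

\subsection{Blocks and planes; the main proposition.}\label{sec:blocks}
Give $V=\Q^n$ the inner product $\langle u,v\rangle=u^tQv$, and put $\Lambda=\Z^n$. We identify a matrix $X=(x_{ik})$ with the element of $V^m$ given by its columns. For a subspace $U$, we write $X_U$ and $\Lambda_U$ for the orthogonal projections of $X$ and $\Lambda$ to $U$.

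Put $s=\lfloor n/2\rfloor$. Divide $\{1,\dots,n\}$ into consecutive blocks $I_1,\dots,I_s$ of size $2$, except that $I_s$ has size $3$ if $n$ is odd. There is a unique orthogonal decomposition $V=V_1\oplus\dots\oplus V_s$ such that $V_1\oplus\dots\oplus V_j$ is spanned by the $e_i$ with $i\in I_1\cup\dots\cup I_j$. The coordinate functions $x_i$ with $i\in I_j$ vanish on $V_1,\dots,V_{j-1}$ and restrict to a basis of $V_j^*$.

Choose a plane $\Pi_j\subset V_j$ on which none of these $x_i$ vanishes identically, and put
$$U_j=V_j+\mathrm{span}\{Q^{-1}e_i:i\in I_j\},\qquad b=\max_j\dim U_j .$$
The rows of $X$ indexed by $I_j$ are determined by $X_{U_j}$. Since $U_s=V_s$, we have $b\leq4$. If $Q$ is diagonal then $U_j=V_j$ for all $j$, so $b=2$ for even $n$ and $b=3$ for odd $n$. Write
$$\sigma=m(n-m-1).$$

\begin{prop}\label{prop:main}
Suppose that $n-m\geq b+3$ and that $p_0$ is sufficiently large in terms of $Q$. Let $X_\infty$ be a real $n\times m$ matrix of rank $m$. For each $p\leq p_0$, let $X_p$ be an $n\times m$ matrix of rank $m$ over $\Q_p$ with entries in $\Z_p^\times$. Let $(T,P)$ run through a sequence, with $T$ integral and symmetric and $P\to\infty$, such that
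\begin{enumerate}
\item $T/P^2\to Q[X_\infty]$, and $T\to Q[X_p]$ $p$-adically for each $p\leq p_0$;
\item $T$ has rank at least $m-1$ modulo every prime $p>p_0$.
\end{enumerate}
Then, for any neighbourhood $\mathcal N$ of $X_\infty$, equation \eqref{gram} has at least $P^{\sigma-o(1)}$ solutions with $X/P\in\mathcal N$ and with every $|x_{ik}|$ prime.
\end{prop}

\subsection{Proposition \ref{prop:main} implies Theorem \ref{thm:main}.}\label{sec:implies}
Suppose that there is a sequence of counterexamples $T$ whose eigenvalues tend to infinity. Put $P^2=\mathrm{tr}\,T$ and take $p_0\geq B$ large. Hypothesis (2) of the proposition holds, because $p^2\nmid\det T$ for $p>p_0$.

Along a subsequence, $T/P^2$ tends to a positive definite matrix, which we write as $Q[X_\infty]$. Along a further subsequence the given local solutions converge, for each $p\leq p_0$, to a matrix $X_p$ with unit entries. It has rank $m$, since the valuation of $\det T$ is bounded. The proposition now gives a contradiction. \qed

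\subsection{Counting integral representations.}\label{sec:count}
In this subsection $W$ is a fixed positive definite rational quadratic space of dimension $k\geq m+3$, and $L\subset W$ is a fixed lattice. We continue to write $Q[Y]$ for the Gram matrix of $Y\in W^m$. For a positive definite rational matrix $S$, let $\X_S$ be the variety $Q[Y]=S$. Its dimension is $\delta=km-m(m+1)/2$, and its integral points are those in $L^m$.

If $Y\in L^m$ has rank $m$, put
$$\Gamma(Y)=\{w\in\Q^m:Yw\in L\}.$$
The \emph{index} of $Y$ is $[\Gamma(Y):\Z^m]$, and $Y$ is \emph{primitive} if its index is $1$. We use the same terms over $\Z_p$. A representation of $S$ of index $d$ is a primitive representation of the lattice $(\Gamma(Y),S)$. That lattice has determinant $d^{-2}\det S$ and minimum at least $d^{-2}\min S$. Here $\min S$ is the least value of $S$ on $\Z^m\setminus\{0\}$.

The invariant form $dY/dS$ defines measures $\omega_v$ on $\X_S(\Q_v)$, with product $\omega$. We recall three standard facts.
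\begin{itemize}
\item The mass $\omega_\infty(\X_S(\R))$ is a constant multiple of $(\det S)^{(k-m-1)/2}$.
\item The map $Y\mapsto Q[Y]$ is submersive at matrices of rank $m$. So if $\phi$ is continuous and compactly supported among such matrices, $\int\phi\,d\omega_v$ is a bounded continuous function of $S$.
\item Let $p$ be odd and $L_p$ self-dual. By Hensel's lemma, each solution of rank $m$ over $\F_p$ lifts to a set of measure $p^{-\delta}$.
\end{itemize}
Let $\Omega_B(S)$ be the set of points of $\X_S(\R)\times\prod_p\X_S(\Z_p)$ whose index at every prime divides the integer $B$.

\begin{prop}\label{prop:count}
There are $A,\kappa>0$ such that the following hold, with implied constants depending only on $W$, $L$ and $B$.
\begin{enumerate}
\item The number of rational points in $\Omega_B(S)$ is $\ll\omega(\Omega_B(S))$.
\item Let $\phi=\phi_\infty\phi_f$ be a function on $\Omega_B(S)$. Suppose that $\phi_\infty$ and its derivatives along a fixed basis of $\so(W_\R)$ are continuous and bounded by $1$. Suppose also that $|\phi_f|\leq1$ and that $\phi_f(Y)$ depends only on $Y$ modulo $q$. Then
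$$\sum_{Y\in\X_S(\Q)\cap\Omega_B(S)}\phi(Y)=\int_{\Omega_B(S)}\phi\,d\omega+O\big(q^A(\min S)^{-\kappa}\omega(\Omega_B(S))\big).$$
\end{enumerate}
\end{prop}

This is proved in the Appendix. The local factors are estimated by the next lemma, whose constants depend only on $k$ and on the degree in (3).

\begin{lemma}\label{lem:finite}
Consider a nondegenerate quadratic space of dimension $k\geq m+3$ over $\F_p$, with $p$ odd. Let $S$ be a symmetric matrix over $\F_p$, and let $\mathbf Y$ be the variety of its representations of rank $m$.
\begin{enumerate}
\item We have $|\mathbf Y(\F_p)|\ll p^\delta$. This number is $p^\delta(1+O(p^{-2}))$ if $S$ is nonsingular, and $p^\delta(1+O(p^{-1}))$ if $S$ has rank $m-1$.
\item Let $S$ be nonsingular, $\xi$ a nonzero vector and $t\in\F_p^m$. The proportion of $Y\in\mathbf Y(\F_p)$ with $\langle\xi,Y\rangle=t$ is $p^{-m}(1+O(p^{-1}))$.
\item Let $S$ have rank at least $m-1$. A polynomial of bounded degree which is not identically zero on $\mathbf Y(\overline{\F}_p)$ vanishes on a proportion $O(1/p)$ of $\mathbf Y(\F_p)$. If $S$ is nonsingular and $\xi\neq0$ is isotropic, the same holds for the subvariety $\mathbf Y_\xi$ given by $\langle\xi,Y\rangle=0$.
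\end{enumerate}
\end{lemma}

\begin{proof}
The variety $\mathbf Y$ is smooth of dimension $\delta$ and has bounded degree, which gives the first bound. In a nondegenerate space of dimension $h\geq3$, the number of nonzero vectors of a given norm is $p^{h-1}(1+O(1/p))$. The error improves to $O(p^{-2})$ if $h\geq4$ and the norm is nonzero. To finish (1), diagonalize $S$, with any zero entry last, and choose the columns in turn.

By Witt's theorem, the proportion in (2) can be computed by fixing $Y$ and letting $\xi$ vary among the nonzero vectors of its norm. The condition fixes the projection of $\xi$ to the span of $Y$. It remains to choose a vector of prescribed norm in a nondegenerate space of dimension $k-m\geq3$. This gives (2).

Over $\overline{\F}_p$, Witt's theorem shows that $\mathbf Y$ is an orbit of the orthogonal group, and that $\mathbf Y_\xi$ is an orbit of the stabilizer of $\xi$. In both cases the stabilizer of a point contains a reflection. Hence these varieties are orbits of the connected groups $\SO_k$ and $\SO_{k-2}\ltimes\mathbb G_a^{k-2}$, and are geometrically irreducible. The counts above apply over every finite extension of $\F_p$, so the dimensions are $\delta$ and $\delta-m$. The zero set in (3) has smaller dimension and bounded degree, and (3) follows.
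\end{proof}

In particular, if $\nu(S)$ is the number of primes at which $\det S$ has positive valuation, then
\begin{equation}\label{mass}
\omega(\Omega_1(S))\ll(\det S)^{(k-m-1)/2}e^{O(\nu(S))}.
\end{equation}

\subsection{A set of representations with many rotations.}\label{sec:thin}
We turn to the proof of Proposition \ref{prop:main}. From now on $P$ is large, and implied constants may depend on $Q$, $p_0$, $\mathcal N$ and the $X_v$.

Fix an orthogonal basis of each $U_j$. We use only finitely many subspaces of $V$: the lines spanned by these bases and by the $Q^{-1}e_i$, and the spaces $V$, $V_j$, $\Pi_j$, $U_j$, $U_j\cap\Pi_J$. We take $p_0$ so large that, for $p>p_0$, each of them meets $\Lambda_p$ in a self-dual lattice, and their intersections commute with reduction modulo $p$. We also require the quantities $O(1/p)$ supplied by Lemma \ref{lem:finite} to be at most $1/2$ in size.

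\subsubsection{General position.}
We may assume that the projection of each $X_v$ to each $U_j^\perp$ has rank $m$. Indeed, for a nonzero vector $u$, the $g\in\SO_n$ such that $u$ lies in the span of $gX_v$ form a subvariety of codimension at least $n-1-m$. This exceeds the dimension of the projective space of $U_j$. So the condition holds for $gX_v$ for all $g$ in a nonempty Zariski open set, and we replace $X_v$ by $gX_v$ with $g$ close to $1$.

Choose an integer $M$ whose prime factors are the primes $p\leq p_0$. We take it so divisible that the congruences
\begin{equation}\label{small}
X\equiv X_p\pmod{M\Z_p}\qquad(p\leq p_0)
\end{equation}
force $X$ and all the $X_{U_j^\perp}$ to have bounded index at these primes. The index of $X_{U^\perp}$ is always taken in the lattice $\Lambda_{U^\perp}$.

Choose also a smooth function $0\leq\psi\leq1$, compactly supported in $\mathcal N$, with $\psi(X_\infty)=1$. We take its support so small that, for some $c_0>0$,
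\begin{equation}\label{round}
\psi(X/P)\neq0\quad\Longrightarrow\quad\min Q[X_{U_j^\perp}]\geq c_0P^2\ \text{ for all }j.
\end{equation}

\subsubsection{The rotations.}
Let $\varepsilon,\eta>0$ be sufficiently small constants, and put
$$\ell=(\log P)^\varepsilon,\qquad a_j=\lfloor\ell^{4j-2}\rfloor,\qquad w_j=\exp(\ell^{4j}),\qquad y=P^\eta.$$
The proper similitudes of $\Pi_j$, together with $0$, form an imaginary quadratic field $K_j$. An element of $K_j$ multiplies the inner product by its norm. Fix $M'$ such that $M'\mathcal O_{K_j}\Lambda_{\Pi_j}\subset M\Lambda$ for all $j$.

By the prime ideal theorem for ray classes, there are $\gg e^{2\ell}/\ell$ primes in $(e^\ell,e^{2\ell}]$ of the form $p=\pi_p\bar\pi_p$, with $\pi_p\in\mathcal O_{K_j}$ and $\pi_p\equiv1\pmod{M'}$. For each $j$ choose $a_j$ of them, avoiding the $O(\log P)$ prime factors of $\det T$ and using no prime twice. Let $D_j$ be their product, and $D=\prod_jD_j$. Then
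$$\log D_j\ll\ell^{4j-1},\qquad\sum_{p\mid D}\frac1p\ll e^{-\ell/2}.$$

Let $\cA_j$ be the set of the $2^{a_j}$ products obtained by choosing one of $\pi_p,\bar\pi_p$ for each $p\mid D_j$. They all have norm $D_j$. Put $\cA=\prod_j\cA_j$. We let $\alpha=(\alpha_j)\in\cA$ act on $V$ by $\alpha_j$ on $\Pi_j$, and by the identity on the orthogonal complement of these planes.

Let $\cS_\alpha$ be the set of integral solutions of \eqref{gram} which satisfy \eqref{small}, are primitive at all $p>p_0$, and satisfy
\begin{equation}\label{thin}
X_{\Pi_j}\in(\alpha_j\Lambda_{\Pi_j})^m\qquad(1\leq j\leq s).
\end{equation}
For $p\mid D_j$, the image of $\alpha_j\Lambda_{\Pi_j}$ modulo $p$ is an isotropic line $\F_p\xi_p$ in the reduction of $\Pi_j$. Thus \eqref{thin} says that $\langle\xi_p,X\rangle\equiv0\pmod p$ for all $p\mid D$.

\begin{lemma}\label{lem:Z}
The set $\cZ=\alpha^{-1}\cS_\alpha$ does not depend on $\alpha$.
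\end{lemma}

\begin{proof}
Let $\alpha Z\in\cS_\alpha$ and $\alpha'\in\cA$. We have $Z_{\Pi_j}\in\Lambda_{\Pi_j}^m$ and $\alpha_j'\equiv\alpha_j\pmod{M'}$, so $\alpha'Z-\alpha Z\in(M\Lambda)^m$. Hence $\alpha'Z$ is integral and satisfies \eqref{small}, as well as \eqref{thin} for $\alpha'$. The map $\alpha'\alpha^{-1}$ is an isometry, so \eqref{gram} persists. This map preserves $\Lambda_p$ for $p>p_0$ not dividing $D$, so it preserves primitivity there. At $p\mid D$ primitivity is automatic, since $p\nmid\det T$.
\end{proof}

\subsubsection{Distribution in residue classes.}
Fix $\alpha$. For $p>p_0$, restrict $\omega_p$ to the primitive solutions of \eqref{gram}, imposing also $\langle\xi_p,X\rangle\equiv0$ if $p\mid D$. Let $\P_p$ be the resulting probability measure.

\begin{lemma}\label{lem:dist}
We have $|\cS_\alpha|\gg P^\sigma D^{-m}(\log P)^{-O(1)}$. Let $d\leq y^2$ be prime to $M$. For each $p^t\,\|\,d$, let $E_p$ be a condition on $X$ modulo $p^t$. Then
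$$\E_{X\in\cS_\alpha}\,\psi(X/P)\prod_{p\mid d}1_{E_p}(X)=\bar\psi\prod_{p\mid d}\P_p(E_p)+O(y^{-3}),$$
where $\bar\psi\gg1$ is the mean of $\psi(X/P)$ on $\X_T(\R)$. The same holds with $\psi$ and $\bar\psi$ replaced by $1$.
\end{lemma}

\begin{proof}
Consider the $\omega$-measure of the adelic set defining $\cS_\alpha$. Its real factor is $\asymp P^\sigma$. By continuity and hypothesis (1) of Proposition \ref{prop:main}, the factors at $p\leq p_0$ are $\asymp1$, and $\bar\psi\gg1$. By Lemma \ref{lem:finite}, the factor at $p>p_0$ is $p^{-m}(1+O(1/p))$ if $p\mid D$, is $1+O(1/p)$ if $p\mid\det T$, and is $1+O(p^{-2})$ otherwise. So the measure is $\gg P^\sigma D^{-m}(\log P)^{-O(1)}$.

The set lies in $\Omega_B(T)$ for a fixed $B$, and likewise $\omega(\Omega_B(T))\ll P^\sigma(\log P)^{O(1)}$. Apply Proposition \ref{prop:count} with $q=dMD$. As $\min T\gg P^2$ and $D=P^{o(1)}$, the relative error is at most $y^{2A}P^{-2\kappa+o(1)}$. This is $O(y^{-3})$ if $\eta$ is small.
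\end{proof}

\begin{lemma}\label{lem:local}
Let $p>p_0$. The $\P_p$-probability that $p$ divides a given entry of $X$ is $O(1/p)$. So is the probability that $p$ divides $\det Q[X_{U_j^\perp}]$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:finite}(3), it suffices to show that these polynomials do not vanish identically over $\overline{\F}_p$.

Suppose first that $p\nmid D$. A column of $X$ runs over the orbit of a nonzero vector, and this orbit spans the whole space. Since $T$ has rank at least $m-1$, we can choose $X_{U_j}$ so that $T-Q[X_{U_j}]$ is nonsingular. This matrix can then be represented in $U_j^\perp$.

Suppose now that $p\mid D$. A column runs over all the vectors of a given norm in $\xi_p^\perp\setminus\overline{\F}_p\xi_p$, and these span $\xi_p^\perp$. The coordinate $x_i$ does not vanish on this hyperplane, because $Q^{-1}e_i$ is not isotropic modulo $p$. Finally, $U_j^\perp\cap\xi_p^\perp$ contains a nondegenerate space of dimension $n-b-2\geq m$. Representing $T$ there gives $Q[X_{U_j^\perp}]=T$, which is nonsingular.
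\end{proof}

\subsection{The fibres of the projection to $U_j$.}\label{sec:fibres}
Fix $\alpha$ and $j$, and write $U=U_j$. For $X\in\cS_\alpha$ put
$$Y=X_{U^\perp},\qquad S=Q[Y]=T-Q[X_U].$$
The number $\det S$ has bounded denominator and size $O(P^{2m})$. We call $X$ \emph{good} if
\begin{itemize}
\item[(a)] no prime factor of $D$ divides $\det S$;
\item[(b)] at most $\ell$ primes greater than $p_0$ divide $\det S$;
\item[(c)] the part of the index of $Y$ prime to $M$ is at most $e^{m\ell}$.
\end{itemize}
These conditions depend only on $Y$.

\begin{lemma}\label{lem:good}
All but a proportion $O(e^{-\ell/2})$ of the elements of $\cS_\alpha$ are good.
\end{lemma}

\begin{proof}
By Lemmas \ref{lem:dist} and \ref{lem:local}, condition (a) fails with probability $O(\sum_{p\mid D}1/p)$.

If (b) fails, put $t=\lfloor\eta\ell/3m\rfloor$. The product of the $t$ smallest primes in question is at most $y$. By the same lemmas, the probability of this is at most
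$$\frac{(O(\log\log P))^t}{t!}+O(y^{-2})\ll e^{-\ell}.$$

For (c), we first treat the primes $p_0<p\leq y$. Suppose that $\Gamma(Y)/\Z^m$ has an element of order $p^t$. Then $Yw\equiv0\pmod{p^t}$ for some primitive $w\in\Z_p^m$. As $X$ is primitive at $p$, its span modulo $p^t$ contains a primitive vector of $U$.

Up to units there are $O(p^{t(b-1)})$ such vectors. By Witt's theorem over $\Z/p^t\Z$, the orbit of each under $\SO(\Lambda_p)$ has $\gg p^{t(n-1)}$ elements, while the span of $X$ has $p^{tm}$ elements. If $p\nmid D$ then $\P_p$ is invariant under $\SO(\Lambda_p)$, so the event has probability
$$\ll p^{t(b+m-n)}\leq p^{-3t}.$$
Primes dividing $D$ do not divide the index when (a) holds. If the part of the exponent of $\Gamma(Y)/\Z^m$ composed of primes in $(p_0,y]$ exceeds $e^\ell$, it has a divisor $d$ with $e^\ell<d\leq e^\ell y$. By Lemma \ref{lem:dist} this has probability $\ll\sum_{d>e^\ell}d^{-2}+y^{-1}\ll e^{-\ell}$.

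It remains to count the $X$ for which the $y$-smooth part of the index of $Y$ is $e^{O(\ell)}$, but the index has a prime factor $p>y$. We show that there are at most $P^{\sigma+o(1)}/y$ of them. This suffices, by the lower bound for $|\cS_\alpha|$.

Let $v_1,\dots,v_u$ be our orthogonal basis of $U$. Write the projection of $X$ to $\Q v_i$ as $v_iz_i$, scaling $v_i$ so that it generates $\Lambda_{\Q v_i}$. Then $z_i$ is an integral row vector of size $O(P)$. Let $Y_i$ be the projection of $X$ to $\{v_1,\dots,v_i\}^\perp$, and put $S_i=Q[Y_i]$. Thus
$$S_0=T,\qquad S_i=S_{i-1}-\langle v_i,v_i\rangle z_i^tz_i,\qquad S_u=S.$$
All the $S_i$ are positive definite, and $\Gamma(Y_i)\subset\Gamma(Y)$. Call $S_i$ \emph{tame} if its rank is at least $m-1$ modulo every $p>y$. The matrix $S_0$ is tame. Suppose that $z_1,\dots,z_{i-1}$ are given and that $S_{i-1}$ is tame. We make two observations.

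First, only $O(P^m/y)$ choices of $z_i$ give an $S_i$ which is not tame. Indeed, such a failure can occur only at one of the $O(1)$ primes $p>y$ dividing $\det S_{i-1}$. At that prime, $z_i$ must annihilate the kernel of $S_{i-1}$ modulo $p$.

Second, for any $z_i$ there are at most $P^{\sigma-im+o(1)}$ choices of $Y_i$. At most $P^{\sigma-im+o(1)}/y$ of them are imprimitive at some $p>y$. To see this, sort the $Y_i$ by the lattice $\Gamma=\Gamma(Y_i)$. As $n-i-m-1\geq2$, Proposition \ref{prop:count}(1) and \eqref{mass} show that a lattice of index $d$ contributes at most $P^{\sigma-im+o(1)}d^{-2}$. There are $e^{O(\ell)}=P^{o(1)}$ choices for the $y$-smooth part of $\Gamma/\Z^m$. For $p>y$, its $p$-part is a subgroup of $S_i^{-1}\Z_p^m/\Z_p^m$. This group has rank at most $2$, so it has at most $2p^t$ subgroups of order $p^t$. It is trivial for all but $O(1)$ of these primes. The observation follows, since $\sum_{t\geq1}2p^tp^{-2t}\ll1/y$.

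If some $S_i$ is not tame, take the least such $i$. The number of such $X$ is at most
$$P^{(i-1)m}\cdot P^my^{-1}\cdot P^{\sigma-im+o(1)}.$$
If all the $S_i$ are tame, the second observation with $i=u$ bounds the number by $P^{um}\cdot P^{\sigma-um+o(1)}/y$.
\end{proof}

\begin{lemma}\label{lem:fibre}
Fix a value of $X_U$ for which $\min S\geq c_0P^2$. The number of good $X\in\cS_\alpha$ with this projection is at most
$$e^{O(\ell)}P^{\sigma-m\dim U}\prod_{J:\,\Pi_J\not\subset U}D_J^{-m}.$$
\end{lemma}

\begin{proof}
Suppose that $\Pi_J\not\subset U$ and $p\mid D_J$. The intersection $\Pi_J\cap U$ is zero or a line which is anisotropic modulo $p$. So $\xi_p$ has a nonzero projection $\xi_p'$ to $U^\perp$ modulo $p$. Once $X_U$ is fixed, \eqref{thin} prescribes $\langle\xi_p',Y\rangle$ modulo $p$.

By (c) there are $e^{O(\ell)}$ possibilities for $\Gamma=\Gamma(Y)$. By (a), each has index prime to $D$. Fix one, and regard $Y$ as a primitive representation of $(\Gamma,S)$ in $\Lambda_{U^\perp}$. The codimension is at least $3$, and the minimum of $(\Gamma,S)$ is at least $P^{2-o(1)}$.

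By \eqref{mass} and (b), the adelic primitive representations have measure at most $e^{O(\ell)}P^{\sigma-m\dim U}$. By (a) and Lemma \ref{lem:finite}(2), each of the congruences above cuts this down by a factor $p^{-m}(1+O(1/p))$. The product of the factors $1+O(1/p)$ is bounded. Now apply Proposition \ref{prop:count}(2). Its relative error $D^AP^{-2\kappa+o(1)}$ is less than $D^{-m}$.
\end{proof}

\subsection{Averages over rotations.}\label{sec:rot}
For an integer $x$, put $\theta(x)=\log|x|$ if $|x|$ is prime, and $\theta(x)=0$ otherwise. Its sieve model is
$$\theta_w(x)=\prod_{p\leq w}\frac{1_{p\nmid x}}{1-1/p}.$$
For a finitely supported function $g$ on $\Z$ we use the unnormalized Gowers norm
$$\|g\|_{U^3}^8=\sum_{x,h_1,h_2,h_3\in\Z}\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}g(x),\qquad\Delta_hg(x)=g(x+h)\overline{g(x)}.$$
It is unchanged by translation, by multiplication by a character, and by transporting $g$ from $\Z$ to $h\Z$. We write $e(t)=e^{2\pi it}$.

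\begin{lemma}\label{lem:gowers}
There is $\kappa_0>0$ such that, for $2\leq w\leq\exp((\log N)^{\kappa_0})$,
$$\|(\theta-\theta_w)1_{[-N,N]}\|_{U^3}\ll N^{1/2}w^{-1/8}.$$
\end{lemma}

\begin{proof}
It suffices to work on $[1,N]$. Put $w_*=\exp((2\log N)^{1/10})$. According to \cite[Proposition 1.3]{GP}, the difference between the von Mangoldt function and $\theta_{w_*}$ on $[1,N]$ has norm $\ll N^{1/2}\exp(-(\log N)^{\kappa_1})$, for an absolute $\kappa_1>0$. Proper prime powers contribute $N^{1/4+o(1)}$.

It remains to compare $\theta_{w_*}$ with $\theta_w$, for $w\leq w_*$. This is standard (cf.\ \cite{KMTT}). Expand the eighth power of the norm of their difference into $2^8$ signed terms. Each is a sum, over the integer points of one fixed polytope of volume $\asymp N^4$, of a product of models evaluated at eight linear forms. By the fundamental lemma of the sieve, it equals the volume times $(1+O(1/w_*))\prod_{p\leq w_*}\beta_p$, where $\beta_p$ is the local mean.

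The eight forms are pairwise independent modulo every prime, so $\beta_p=1+O(p^{-2})$. For $p\leq w$ the factors $\beta_p$ are the same in all the terms. The signed sum is therefore $O(N^4/w)$.
\end{proof}

We take $\varepsilon$ so small that $(4s+1)\varepsilon<\min(\kappa_0,1)$.

\begin{lemma}\label{lem:vn}
Let $r\in\{2,3\}$. Let $(l_i)$ and $(l_i')$ be two bases of $(\Q^r)^*$, with integer coefficients of size at most $H$, such that no $l_i$ is proportional to any $l_k'$. Let $g_i,g_i'$ be functions on $\Z$, bounded by $1$ and supported in $[-N,N]$. Then, for any box $\cB\subset[-N,N]^r$ and any real linear form $\lambda$,
$$\sum_{z\in\cB\cap\Z^r}e(\lambda(z))\prod_{i=1}^rg_i(l_i(z))g_i'(l_i'(z))\ll(H\log N)^{O(1)}N^{r-1/2}\|g_1\|_{U^3}.$$
\end{lemma}

\begin{proof}
Since the $l_i$ form a basis, the phase can be absorbed into the $g_i$. Choose a prime $q\asymp H^3N$ large enough that there is no wrapping around modulo $q$, and that the hypotheses on the forms persist modulo $q$. View the sum as one over $\F_q^r$. Expand $1_\cB$ in characters, at a cost $O((\log q)^r)$, and absorb these as well.

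Some $l_k'$ occurs with nonzero coefficient in the expansion of $l_1$ in the second basis. Divide the forms other than $l_1$ into the three classes
$$\{l_i:i\neq1\},\qquad\{l_i':i\neq k\},\qquad\{l_k'\}.$$
None of them has $l_1$ in its span. For such a system, the generalized von Neumann inequality (three applications of Cauchy--Schwarz; see \cite{GT} or \cite[Theorem 2.3]{GW}) bounds the mean over $\F_q^r$ by the normalized $U^3(\F_q)$ norm of $g_1$. That norm is $q^{-1/2}\|g_1\|_{U^3}$.
\end{proof}

All solutions of \eqref{gram} have entries in $[-N,N]$ for some $N\asymp P$. From now on we set $\theta$ and $\theta_w$ equal to zero away from the integers in this interval. For $X\in V^m$ put
$$\Theta_j(X)=\prod_{i\in I_j}\prod_{k=1}^m\theta(x_{ik}),\qquad\Theta_j^\sharp(X)=\prod_{i\in I_j}\prod_{k=1}^m\theta_{w_j}(x_{ik}).$$
Both are $(\log P)^{O(1)}$.

Let $r=\dim V_j$. Let $U_j'$ be the orthogonal complement of $V_j$ in $U_j$. Consider the lattice $\Lambda_{\Pi_j}\oplus\Lambda_{V_j\cap\Pi_j^\perp}$ in $V_j$, with a basis adapted to this sum. In it choose a box $\cB_j$, centred at $0$, containing the columns of $Z_{V_j}$ for all $Z\in\cZ$. We can take its sides to be $\asymp PD_j^{-1/2}$ along $\Pi_j$, and $\asymp P$ in the remaining direction, if there is one. Thus $|\cB_j|\asymp P^r/D_j$.

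\begin{lemma}\label{lem:mean}
Let $X'\in\Lambda_{U_j'}^m$ have size $O(P)$, and let $\lambda$ be a real linear form on $V^m$. Then
$$\E_{z\in\cB_j^m}\Big|\E_{\alpha_j\in\cA_j}(\Theta_j-\Theta_j^\sharp)(\alpha_jz+X')\,e(\lambda(\alpha_jz))\Big|^2\ll(\log P)^{O(1)}2^{-a_j}.$$
\end{lemma}

\begin{proof}
Expand the square as an average over pairs $\alpha_j,\alpha_j'$. Suppose that $x_i\circ\alpha_j$ and $x_k\circ\alpha_j'$ are proportional on $V_j$ for some $i,k\in I_j$. Both are nonzero on $\Pi_j$, so the rotation $\alpha_j'\alpha_j^{-1}$ is determined up to sign by $i$ and $k$. Such pairs make up a proportion $O(2^{-a_j})$, and we bound their contribution trivially.

For any other pair, write each copy of $\Theta_j-\Theta_j^\sharp$ as a telescoping sum of products of functions of single entries. Each product has one factor $\theta-\theta_{w_j}$. The average over $z$ then factors over the $m$ columns.

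Apply Lemma \ref{lem:vn} to a column containing the factor $\theta-\theta_{w_j}$, and bound the other columns trivially. Here the two bases are $(hx_i\circ\alpha_j)$ and $(hx_i\circ\alpha_j')$, where $h$ is a fixed common denominator, and $X'$ merely translates the functions. By Lemma \ref{lem:gowers}, the result is
$$\ll(D_j\log P)^{O(1)}w_j^{-1/8}=\exp\big(O(\ell^{4j-1})-\ell^{4j}/8\big)\ll2^{-a_j}.\qedhere$$
\end{proof}

\subsection{Conclusion of the proof of Proposition \ref{prop:main}.}\label{sec:end}
Choose $(\alpha,Z)$ uniformly in $\cA\times\cZ$, and put $X=\alpha Z$. By Lemma \ref{lem:Z}, $X$ is uniform in $\cS_\alpha$ for each $\alpha$. For $0\leq j\leq s$ define
$$N_j=\E\ \psi(X/P)\prod_{J\leq j}\Theta_J^\sharp(X)\prod_{J>j}\Theta_J(X).$$
We shall prove that
\begin{equation}\label{goal}
N_s\gg(\log P)^{-O(1)},\qquad|N_{j-1}-N_j|\ll e^{-\ell/3}\quad(1\leq j\leq s).
\end{equation}
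It follows that $N_0\gg(\log P)^{-O(1)}$. Hence, for some $\alpha$, a proportion $\gg(\log P)^{-O(1)}$ of the $X\in\cS_\alpha$ have $X/P\in\mathcal N$ and all $|x_{ik}|$ prime. Since $|\cS_\alpha|\geq P^{\sigma-o(1)}$, this proves the proposition.

\subsubsection{The sieve.}
On $\cS_\alpha$ all entries are prime to $M$. So there we have $\prod_{J\leq j}\Theta_J^\sharp=c_j\chi_j$, with a constant $1\leq c_j\ll(\log P)^{O(1)}$. Here $\chi_j$ is the indicator of the event that no $E_p$ with $p_0<p\leq w_j$ occurs, and $E_p$ is the event that $p$ divides an entry in some block $I_J$ with $J\leq j$ and $p\leq w_J$. By Lemma \ref{lem:local} and the choice of $p_0$, we have $\P_p(E_p)\leq\min(1/2,O(1/p))$.

The fundamental lemma of the sieve \cite[Lemma 6.3]{IK} supplies weights $\lambda_d^\pm$, independent of $\alpha$, bounded by $1$ and supported on squarefree $d\leq w_j^\ell$, such that the functions
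$$\chi_j^\pm=\sum_d\lambda_d^\pm\prod_{p\mid d}1_{E_p}$$
satisfy $\chi_j^-\leq\chi_j\leq\chi_j^+$, and
$$\sum_d\lambda_d^\pm\prod_{p\mid d}\P_p(E_p)=(1+O(e^{-\ell}))\prod_{p_0<p\leq w_j}(1-\P_p(E_p)).$$
Since $w_j^\ell\leq y$, Lemma \ref{lem:dist} gives
\begin{equation}\label{sieve}
\E\,\psi(X/P)\chi_j^-(X)\gg(\log P)^{-O(1)},\qquad\E(\chi_j^+-\chi_j^-)\ll e^{-\ell}.
\end{equation}
The first of these, with $j=s$, is the first assertion of \eqref{goal}. We also put $c_0=1$ and $\chi_0^\pm=1$.

\subsubsection{Replacing one block.}
Fix $j$, and fix $\alpha_J$ for all $J\neq j$. The following do not depend on $\alpha_j$: the projections $Y=X_{U_j^\perp}$ and $X'=X_{U_j'}$, and the rows of $X$ in the blocks $J>j$.

Let $\cZ_0$ be the set of $Z$ for which $X$ is good and $\min Q[Y]\geq c_0P^2$. In the expression for $N_{j-1}-N_j$, restrict $Z$ to $\cZ_0$ and then replace $\chi_{j-1}$ by $\chi_{j-1}^+$. By \eqref{round}, Lemma \ref{lem:good} and \eqref{sieve}, this costs $O(e^{-\ell/3})$.

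The function $\chi_{j-1}^+$ is a sum of at most $\exp(\ell^{4j-3})$ bounded functions, each periodic with period at most $\exp(\ell^{4j-3})$. Fourier inversion therefore gives, for integral $X$,
$$\psi(X/P)\chi_{j-1}^+(X)=\int e(\lambda(X))\,d\mu(\lambda),$$
where $\mu$ is a measure on real linear forms, of total variation $\exp(O(\ell^{4j-3}))$. Write $z=Z_{V_j}$, and take outside the average over $\alpha_j$ all factors that do not depend on it. What remains of $N_{j-1}-N_j$ is at most
\begin{equation}\label{remain}
\exp(O(\ell^{4j-3}))\ \sup_\lambda\ \E_{Z\in\cZ}\,1_{\cZ_0}(Z)\,\Phi_\lambda(z,X'),
\end{equation}
where
$$\Phi_\lambda(z,X')=\Big|\E_{\alpha_j}(\Theta_j-\Theta_j^\sharp)(\alpha_jz+X')\,e(\lambda(\alpha_jz))\Big|.$$

For any fixed $\alpha_j$, the pair $(z,X')$ determines $X_{U_j}$. By Lemmas \ref{lem:dist} and \ref{lem:fibre}, the probability that $Z$ lies in $\cZ_0$ and gives a prescribed pair is at most
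$$e^{O(\ell)}P^{-m\dim U_j}\prod_{J:\,\Pi_J\subset U_j}D_J^m.$$
There are $|\cB_j|^m\asymp P^{mr}D_j^{-m}$ possible values of $z$. If $\Pi_J\subset U_j$ with $J\neq j$, then $\Pi_J=U_j'$, because $\dim U_j'\leq2$. So by \eqref{thin} the number of possible values of $X'$ is
$$\ll P^{m\dim U_j'}\prod_{J\neq j:\,\Pi_J\subset U_j}D_J^{-m}.$$
The powers of $P$ and of all the $D_J$ cancel. Thus the expectation in \eqref{remain} is at most $e^{O(\ell)}\sup_{X'}\E_{z\in\cB_j^m}\Phi_\lambda(z,X')$. By Cauchy--Schwarz and Lemma \ref{lem:mean}, the quantity \eqref{remain} is at most
$$\exp(O(\ell^{4j-3}))\,2^{-a_j/2}.$$
Since $a_j=\lfloor\ell^{4j-2}\rfloor$, this is $O(e^{-\ell})$. We have proved \eqref{goal}, and with it Proposition \ref{prop:main} and Theorem \ref{thm:main}. \qed

\section{Extensions and problems}
We mention two questions which the argument leaves open.
\begin{enumerate}
\item \emph{Smaller codimension.} In view of \cite{GP} and \cite{ELMW}, one may hope that $n-m\geq3$ suffices. Our obstacle is Lemma \ref{lem:fibre}. The saving from one plane is much smaller than the moduli attached to the later planes. We therefore need those congruences to cut down each fibre by the expected factor, and we prove this only for fibres of codimension at least $3$.
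\item \emph{An asymptotic formula.} Our solutions lie in the thin classes \eqref{thin}, and we obtain no asymptotic formula for the number of all prime solutions. A solution admits a rotation of $\Pi_j$ with denominator $p$ with probability $O(p^{-m})$. For $m\geq2$ these probabilities have a finite sum, so a typical solution should admit very few rotations. A different idea seems to be needed.
\end{enumerate}

\appendix
\section{}
We prove Proposition \ref{prop:count}, keeping the notation of \S\ref{sec:count}. The argument follows the passage from representations to orbits of the stabilizer in \cite{EV,ELMW}. We give it in full because we need the dependence on the modulus.

\subsection{Equidistribution of orbits of the stabilizer.}
Let $\G=\SO(W)$ and $K=\G(\R)\times\prod_p\SO(L_p)$. Let $K(q)$ be the principal congruence subgroup of level $q$ in the finite part of $K$. For a proper subspace $E\subset W$ of dimension at least $3$, let $\H=\SO(E)\subset\G$.

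Write $G^+$ and $H^+$ for the images in $\G(\A)$ of the adelic points of the two spin groups. Square brackets denote the orbit of the identity in $\G(\Q)\backslash\G(\A)$, with its invariant probability measure. The height $\mathrm{ht}(\mathfrak m)$ of a rational subalgebra $\mathfrak m\subset\so(W)$ is the covolume of the lattice $\mathfrak m\cap\mathrm{End}(L)$.

The following is the special case that we need of the main equidistribution theorem of \cite{ELMW}.

\begin{thm}[Einsiedler--Lindenstrauss--Mohammadi--Wieser]\label{thm:elmw}
There are $A_1,\kappa_2>0$, depending only on $\dim W$, such that every $K(q)$-invariant $C^1$ function $F$ on $\G(\Q)\backslash\G(\A)$ satisfies
$$\Big|\int_{[H^+]}F-\int_{[G^+]}F\Big|\ll_{W,L}q^{A_1}\|F\|_{C^1}\big(\min_{\mathfrak m}\mathrm{ht}(\mathfrak m)\big)^{-\kappa_2}.$$
Here $\mathfrak m$ runs over the Lie algebras of the proper semisimple $\Q$-subgroups of $\G$ containing $\H$.
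\end{thm}

\begin{lemma}\label{lem:height}
Let $\mathfrak m$ be a proper rational subalgebra of $\so(W)$ containing $\so(E)$. Then $L\cap E^\perp$ contains a nonzero vector of length $\ll\mathrm{ht}(\mathfrak m)^{O(1)}$.
\end{lemma}

\begin{proof}
As a module for $\so(E)$, we have $\so(W)=\so(E)\oplus(E\wedge E^\perp)\oplus\so(E^\perp)$. The module $E$ is absolutely irreducible and nontrivial. Hence
$$\mathfrak m=\so(E)\oplus(E\wedge W')\oplus\mathfrak m'$$
for some $W'\subset E^\perp$ and $\mathfrak m'\subset\so(E^\perp)$. Put $E'=E\oplus W'$. Taking brackets shows that $\mathfrak m$ contains $\so(E')$ and preserves $E'$. In particular $E'\neq W$.

The projection onto $E'$ commutes with $\mathfrak m$, so the commutant of $\mathfrak m$ contains non-scalar elements. By Minkowski's theorem, $\mathfrak m$ has a basis of integer matrices of size $\ll\mathrm{ht}(\mathfrak m)$. By Cramer's rule, the commutant then contains a non-scalar integer matrix $C$ of size $\ll\mathrm{ht}(\mathfrak m)^{O(1)}$.

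Since $C$ commutes with $\so(E')$, it preserves $(E')^\perp$ and acts on $E'$ by a rational scalar $c$. Being an eigenvalue of $C$, the number $c$ is an integer of size $\ll\|C\|$. A nonzero column of $C-c$ is the required vector.
\end{proof}

\subsection{Proof of Proposition \ref{prop:count}.}
The set $\Omega_B(S)$ is a finite union of $K$-orbits. Indeed, at each prime it is compact and the orbits are open, and at almost all places there is only one orbit. It suffices to prove both assertions, uniformly, with a single orbit $\Omega$ in place of $\Omega_B(S)$.

By the Hasse--Minkowski theorem there is a point $Y_0\in\X_S(\Q)$. Let $E$ be the orthogonal complement of its columns, so that $\H=\SO(E)$ is its stabilizer. By Witt's theorem, $\G(\Q)$ is transitive on $\X_S(\Q)$ and $\G(\A)$ is transitive on $\X_S(\A)$. Write $\Omega=Kg^{-1}Y_0$, and put $K_H=\H(\A)\cap gKg^{-1}$. With Tamagawa measures on both groups,
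$$\omega(\Omega)=\mathrm{vol}(K)/\mathrm{vol}(K_H),$$
and both Tamagawa numbers equal $2$.

Define
$$F(x)=\sum_{\gamma\in\G(\Q)}1_K(\gamma x)\,\phi(\gamma xg^{-1}Y_0).$$
This function is $K(q)$-invariant. It has $\|F\|_{C^1}\ll1$, since $\G(\Q)\cap K$ is a fixed finite group. The set of $h\in\H(\A)$ with $\gamma hg\in K$ is a coset of $K_H$ if $\gamma Y_0\in\Omega$, and is empty otherwise. Unfolding therefore gives
\begin{equation}\label{unfold}
\sum_{Y\in\X_S(\Q)\cap\Omega}\phi(Y)=\frac{2\,\omega(\Omega)}{\mathrm{vol}(K)}\int_{[\H(\A)]}F(hg)\,dh,\qquad\int_\Omega\phi\,d\omega=\frac{2\,\omega(\Omega)}{\mathrm{vol}(K)}\int_{[\G(\A)]}F.
\end{equation}
Taking $\phi=1$ proves the first assertion of the proposition.

For the second, decompose the integral over $[\H(\A)]g$ into integrals over the orbits $[H^+]hg$, with $h\in\H(\A)$. Write $hg=\gamma\rho k$, where $\gamma\in\G(\Q)$, $k\in K$, and $\rho$ belongs to a fixed finite set of representatives for $\G(\Q)\backslash\G(\A)/K$. Then $[H^+]hg=[\gamma^{-1}H^+\gamma]\rho k$.

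The group $\gamma^{-1}\H\gamma$ is the stabilizer of $Y_1=\gamma^{-1}Y_0$, and $Y_1=\rho kg^{-1}Y_0\in\rho\Omega$. Thus $Y_1$ represents $S$ in the lattice $\rho L$, with index dividing $B$. Every nonzero vector of $L$ in the span of $Y_1$ therefore has squared length $\gg\min S$. By Lemma \ref{lem:height}, the minimal height in Theorem \ref{thm:elmw} for this group is $\gg(\min S)^c$, for some fixed $c>0$.

Apply that theorem to $x\mapsto F(x\rho k)$, which has level $O(q)$. We obtain
$$\int_{[H^+]}F(xhg)\,dx=\bar F(hg)+O\big(q^A(\min S)^{-\kappa}\big),\qquad\bar F(t):=\int_{[G^+]}F(xt)\,dx.$$

The function $\bar F$ factors through the compact abelian group $\G(\A)/\G(\Q)G^+$, and its mean is $\int_{[\G(\A)]}F$. Since $\dim E\geq3$, the spinor norm is surjective on $\H(\Q_p)$ for every $p$. For almost all $p$ it takes all unit values on $\H(\Z_p)$; see \cite[\S\S91--92]{OMeara}. At the real place, the spin group surjects onto $\G(\R)$. Hence $\H(\A)$ maps onto this abelian group, and the mean of $\bar F(hg)$ over $[\H(\A)]$ is $\int_{[\G(\A)]}F$. Together with \eqref{unfold}, this proves the second assertion. \qed

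\end{document}
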